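\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb,mathrsfs,esint}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Kb}{\overline{\mathcal{K}}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Affine-invariant Lipschitz estimates]{Affine-invariant Lipschitz estimates for transmission problems and periodic homogenization}
\author{Claude}
\date{Autonomous unpublished manuscript}

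\begin{abstract}
We prove a Lipschitz estimate for elliptic systems in a composite with finitely many ellipsoidal inclusions. The constant does not depend on the sizes, aspect ratios or mutual distances of the inclusions, and each material may oscillate periodically at its own scale. We then determine which other shapes are allowed. The affine images of a convex body satisfy such an estimate if and only if its Hilbert metric is Gromov hyperbolic, and in dimensions $d\ge3$ the estimate fails for every nonconvex body with smooth connected boundary. The proof rests on a pointwise gradient bound for arbitrary measurable phases. For convex inclusions this bound gives a necessary and sufficient condition for Lipschitz regularity.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivations}
The field in a composite material solves an elliptic system whose coefficients jump across the boundaries of the inclusions. Damage starts where the gradient of the solution is largest, so one wants to know which geometric features of the composite can make the gradient large. The following two examples describe what is known.

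\textbf{Example 1:} Smooth interfaces. After the work of E.~Bonnetier and M.~Vogelius \cite{BV00} on two touching discs, Y.~Li and M.~Vogelius \cite{LV00} and Y.~Li and L.~Nirenberg \cite{LN03} proved that the gradient stays bounded as $C^{1,\alpha}$ inclusions approach each other. Refinements, including $C^{1,\mathrm{Dini}}$ interfaces, are given in \cite{Do12,DX19,KS22}. In homogenization, J.~Zhuge \cite{Zh20} proved the Lipschitz estimate of M.~Avellaneda and F.~Lin \cite{AL87} across a $C^{1,\alpha}$ interface between two unrelated periodic media; see \cite{Jo19,JR21} for flat interfaces. So neither narrow gaps nor fine periodic structure concentrate the field. In all these results the constant depends on the smoothness norm of the interfaces. That norm blows up when an inclusion becomes small, flat or slender, as particles, platelets and fibres are.

\textbf{Example 2:} Ellipsoids. J.~D.~Eshelby \cite{Es57} showed that a uniform load at infinity produces a constant gradient inside a single homogeneous ellipsoid in an infinite homogeneous medium. By the energy estimate, this constant is bounded independently of the axes, although the curvature of the interface can be arbitrarily large. The explicit solution is not available for several inclusions, for variable coefficients, or for other shapes.

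The second example suggests that curvature is the wrong quantity in the first, and that the right hypothesis should be invariant under affine maps of each inclusion separately. A change of variables does not help here. It destroys the ellipticity constants, and it can normalize only one inclusion.

This paper has two aims: (i) to prove an estimate that is uniform in the sizes, aspect ratios, gaps and periods, and to identify the shapes for which it holds; (ii) to find the exact condition on a convex interface under which the gradient is bounded.

\subsection{Assumptions and main results}
Let $d\ge2$, $m\ge1$, $\Lambda\ge1$ and $\alpha\in(0,1)$. A coefficient tensor $A$ is called elliptic if
\begin{equation}\label{ellipticity}
A\xi\cdot\xi\ge\Lambda^{-1}|\xi|^2\quad\text{and}\quad|A\xi|\le\Lambda|\xi|\qquad\text{for all }\xi\in\R^{d\times m}.
\end{equation}
No symmetry is assumed. The materials are given by elliptic tensors $A_i(x,y)$, $0\le i\le M$, where $A_i$ is periodic in $y$ with an arbitrary cell $Y_i$ and
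\begin{equation}\label{holder}
|A_i(x,y)-A_i(x',y')|\le\Lambda\big(|x-x'|+|y-y'|\big)^\alpha .
\end{equation}
This includes H\"older continuous tensors that do not oscillate. Let $\Omega_0,\dots,\Omega_M$ be a measurable partition of $\R^d$ into \emph{phases}. Let $\e_i>0$ be arbitrary and $h_i\in C^\alpha(\R^d;\R^{d\times m})$. We study
\begin{equation}\label{eq.main}
\nabla\cdot(A^\e\nabla u)=\nabla\cdot h,\qquad\text{where } A^\e(x)=A_i(x,x/\e_i)\text{ and }h=h_i\text{ in }\Omega_i .
\end{equation}
Put $\norm{h}_\alpha=\max_i\norm{h_i}_{C^\alpha}$. By the \emph{structure} we mean $d,m,\Lambda,\alpha,M$ and the cells $Y_i$. It includes neither the partition nor the $\e_i$.

A \emph{convex body} is a nonempty bounded open convex set $D$. Its Hilbert metric is
\[
d_D(x,y)=\frac12\log\frac{|a-y|\,|b-x|}{|a-x|\,|b-y|},
\]
where $a,b\in\partial D$ and $a,x,y,b$ lie on a line in this order. We call $D$ \emph{$\delta$-hyperbolic} if Gromov's condition
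\begin{equation}\label{gromov}
d_D(x,y)+d_D(z,w)\le\max\big\{d_D(x,z)+d_D(y,w),\ d_D(x,w)+d_D(y,z)\big\}+\delta
\end{equation}
holds for all $x,y,z,w\in D$. This property is affine invariant. All ellipsoids have it with the same $\delta$, since they are models of hyperbolic space. A convex body is $\delta$-hyperbolic for some $\delta$ if its boundary is $C^2$ with positive curvature \cite{KN02}, or is real analytic \cite{Be03}. Y.~Benoist \cite{Be03} characterized these bodies by a quasisymmetry condition on the boundary.

Our first result is the uniform estimate.

\begin{theorem}\label{thm.Lip}
Let $D_1,\dots,D_N$, $N\ge1$, be disjoint $\delta$-hyperbolic convex bodies, for instance arbitrary disjoint ellipsoids. Assume that each $D_j$ lies in one phase and that the rest of $\R^d$ lies in $\Omega_0$. If $u$ is a weak solution of \eqref{eq.main} in $B_1$, then
\[
\norm{\nabla u}_{L^\infty(B_{1/2})}\le C^N\big(\norm{\nabla u}_{L^2(B_1)}+\norm{h}_\alpha\big),
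\]
where $C$ depends only on $\delta$ and the structure.
\end{theorem}

The inclusions may touch. To our knowledge the theorem is new already for the conductivity equation with two ellipses and constant conductivities. The second result shows that its geometric hypothesis is necessary, even for one inclusion and one fixed pair of isotropic conductors.

\begin{theorem}\label{thm.converse}
Let $\K$ be a family of bounded domains that is invariant under invertible affine maps. Assume that each member is convex or, if $d\ge3$, has connected $C^\infty$ boundary. Suppose that for some $k>0$, $k\ne1$, there is a constant $C$ such that
\begin{equation}\label{est.scalar}
\norm{\nabla u}_{L^\infty(B_{1/2})}\le C\norm{\nabla u}_{L^2(B_1)}
\end{equation}
for all $D\in\K$ and all weak solutions of $\nabla\cdot\big((1+(k-1)\one_D)\nabla u\big)=0$ in $B_1$. Then all members of $\K$ are convex and $\delta$-hyperbolic, with a common $\delta$.
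\end{theorem}

For example, \eqref{est.scalar} fails for the affine images of a smooth solid torus, and for those of a smooth convex body whose boundary contains a segment.

Theorem \ref{thm.Lip} comes from an estimate that assumes nothing about the interfaces. A partition $\{\Omega_i'\}$ is \emph{flat at $x$} if there is a hyperplane through $x$ each side of which lies in a single phase. The two phases may coincide. Define
\[
\beta(x,r)=\min\bigg\{\frac1{|B_r|}\sum_i\big|(\Omega_i\setminus\Omega_i')\cap B_r(x)\big|\ :\ \{\Omega_i'\}\text{ is flat at }x\bigg\}.
\]

\begin{theorem}\label{thm.point}
Let the partition be arbitrary and $0<r\le R\le1$. If $u$ is a weak solution of \eqref{eq.main} in $B_R(x)$, then
\begin{equation}\label{est.point}
\bigg(\fint_{B_r(x)}|\nabla u|^2\bigg)^{1/2}\le C\exp\bigg(C\int_r^R\beta(x,t)\frac{dt}t\bigg)\bigg\{\bigg(\fint_{B_R(x)}|\nabla u|^2\bigg)^{1/2}+\norm{h}_\alpha\bigg\},
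\end{equation}
where $C$ depends only on the structure.
\end{theorem}

This contains the gradient bounds of \cite{LV00,LN03} for disjoint inclusions and \cite[Theorem 1.2(iii)]{Zh20}; see Remark \ref{rmk.earlier}. Our last result says that the integral in \eqref{est.point} is the correct quantity for every convex inclusion. Write $\beta_D$ for the function $\beta$ of the partition $\{\R^d\setminus D,D\}$. If $D$ is convex and $x\in\partial D$, comparison with a supporting half-space gives
\begin{equation}\label{beta.convex}
\beta_D(x,r)=\min\Big\{\Theta(r),\ \frac12-\Theta(r)\Big\},\qquad\text{where }\Theta(r)=\frac{|D\cap B_r(x)|}{|B_r|}.
\end{equation}
Let
\[
J(D)=\sup_{x\in\partial D}\int_0^\infty\beta_D(x,r)\frac{dr}r .
\]
Let $L(D)\in[1,\infty]$ be the best constant in $\norm{\nabla u}_{L^\infty(\frac12B)}\le L(\fint_B|\nabla u|^2)^{1/2}$, taken over all balls $B$, all $\kappa\in\mathbb C$ with $|\kappa|\le1/2$, and all solutions of $\nabla\cdot((1+\kappa\one_D)\nabla u)=0$ in $B$. This equation is a real elliptic system with $m=2$.

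\begin{theorem}\label{thm.sharp}
Let $D$ be any convex body.
\begin{itemize}
\item[(i)] There are $c,C>0$ depending only on $d$ such that $cJ(D)\le L(D)\le Ce^{CJ(D)}$.
\item[(ii)] Let $x\in\partial D$ and $k>1$. There are $c>0$ and a weak solution of $\nabla\cdot((1+(k-1)\one_D)\nabla u)=0$ near $x$ such that, for all small $r$,
\[
\bigg(\fint_{B_r(x)}|\nabla u|^2\bigg)^{1/2}\ge c\exp\bigg(c\int_r^1\beta_D(x,t)\frac{dt}t\bigg).
\]
\end{itemize}
\end{theorem}

Thus a family of convex bodies, affine invariant or not, admits a uniform Lipschitz estimate for all elliptic systems if and only if $J$ is bounded on it. At a single point $x\in\partial D$ we obtain a test of Wiener type: the averages of $|\nabla u|^2$ at $x$ stay bounded for all solutions of all systems if and only if $\int_0^1(\frac12-\Theta(r))\,dr/r<\infty$.

All our estimates are interior ones, and the constants depend on the contrast through $\Lambda$.

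\subsection{Ideas of the proof}
For Theorem \ref{thm.point} we use the excess decay method of \cite{AS16,Sh17}. The excess is measured against the piecewise linear solutions of \cite{Zh20}, and we also use the convergence rate proved there. Two further points are needed.

First, we never flatten the interface. The comparison hyperplane, and the pair of materials on its two sides, may change from one scale to the next. Thin layers and small inclusions then need no special treatment, because each of them is visible only in a few ranges of scales.

Second, the error at each scale has to be linear in $\beta$. The usual argument with Meyers' estimate gives only a small power of $\beta$, which would not match Theorem \ref{thm.sharp}. We obtain the first power by localizing the energy estimate for inhomogeneities of small volume \cite{CV03}. For equations without interfaces, gradient bounds under mean oscillation conditions appear in \cite{DK17,MM21,Ng22}.

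Theorem \ref{thm.Lip} then reduces to a geometric fact. If $D$ is $\delta$-hyperbolic and $x\in\partial D$, there is a single scale $r_0$ such that
\[
\beta_D(x,r)\le C\min\{r/r_0,\ r_0/r\}^\gamma ,
\]
where $C$ and $\gamma>0$ depend only on $d$ and $\delta$. We prove this by affine rescaling and compactness, a method that goes back to J.-P.~Benz\'ecri \cite{Bz60}. Hyperbolicity enters because it is equivalent to the absence of corners in all affine limits. This is an affine form of Benoist's criterion for projective limits \cite{Be03}, and we include a proof. A.~Zimmer \cite{Zi22} used Gromov hyperbolicity in a similar way for the $\bar\partial$-Neumann problem.

Conversely, if an affine limit is a wedge or a checkerboard, the classical corner singularities \cite{Ke74} contradict \eqref{est.scalar}. Theorem \ref{thm.sharp}(i) follows by differentiating in the contrast. Part (ii) uses the positivity of the double layer kernel on convex domains, as in \cite{FSS92}.

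Section 2 collects basic facts on weak solutions. Section 3 contains the stability lemma and the iteration. Theorem \ref{thm.point} is proved in Section 4 and Theorem \ref{thm.Lip} in Section 5. Theorems \ref{thm.converse} and \ref{thm.sharp} are proved in Section 6.

\section{Weak solutions}

A weak solution of \eqref{eq.main} in a ball $B$ is a function $u\in H^1(B;\R^m)$ such that
\[
\int_B(A^\e\nabla u-h)\cdot\nabla\phi=0\qquad\text{for all }\phi\in H^1_0(B;\R^m).
\]
On a Lipschitz interface this encodes the continuity of $u$ and of the normal component of $A^\e\nabla u-h$. We call $u$ an \emph{$A$-solution} if $\nabla\cdot(A\nabla u)=0$. Set
\[
\Phi(u;r)=\inf_{q\in\R^m}\frac1r\fint_{B_r}|u-q| .
\]

We use two standard facts about measurable elliptic tensors $A$. The first is Caccioppoli's inequality in its $L^1$ form, which follows from the usual form by interpolation. For an $A$-solution in $B_r$ and $0<s<1$,
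\begin{equation}\label{caccioppoli}
\bigg(\fint_{B_{sr}}|\nabla u|^2\bigg)^{1/2}\le C_s\Phi(u;r).
\end{equation}
The second is Meyers' estimate. There is $p>2$ such that, if $1/4\le t\le1$ and $z\in H^1_0(B_t)$ solves $-\nabla\cdot(A\nabla z)=g$, then
\begin{equation}\label{meyers}
\norm{\nabla z}_{L^p(B_t)}\le C\norm{g}_{L^2(B_t)}.
\end{equation}

\begin{remark}\label{rmk.h}
It suffices to prove Theorem \ref{thm.point} for $h=0$. Indeed, let $b=\Lambda\norm{h}_\alpha>0$. The function $(u,bx_1)$, with values in $\R^{m+1}$, solves the homogeneous system with materials
\[
\widetilde A_i(\xi,\zeta)=\big(A_i\xi-b^{-1}\zeta_1h_i,\ \zeta\big),\qquad\xi\in\R^{d\times m},\ \zeta\in\R^d .
\]
These satisfy \eqref{ellipticity} and \eqref{holder} with $2\Lambda$ in place of $\Lambda$.
\end{remark}

\begin{remark}
Linear elasticity is covered. Add to the energy density of every phase the same small positive multiple of the null Lagrangian $(\operatorname{tr}\xi)^2-\operatorname{tr}(\xi^2)$. This leaves the weak solutions unchanged, and it turns coercivity on symmetric matrices into \eqref{ellipticity}.
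\end{remark}

\section{Perturbation of a flat interface}

\subsection{Piecewise linear solutions}
A \emph{flat tensor} is a tensor $G=G_+\one_{\{x\cdot\nu>0\}}+G_-\one_{\{x\cdot\nu<0\}}$, where $|\nu|=1$ and $G_\pm$ are constant and elliptic. Let $\mathscr L(G)$ be the space of $G$-solutions in $\R^d$ that are affine on each of the two half-spaces. Define the excess
\[
H_G(u;r)=\inf_{\ell\in\mathscr L(G)}\frac1r\fint_{B_r}|u-\ell|\ \le\ \Phi(u;r).
\]

\begin{definition}\label{def.Lip}
An elliptic tensor $G$ has the \emph{Lipschitz property} with constant $C_0$ if
\[
\norm{\nabla v}_{L^\infty(\frac12B)}\le C_0\bigg(\fint_B|\nabla v|^2\bigg)^{1/2}
\]
whenever $B\subset B_1$ is a ball and $v$ is a $G$-solution or a $G^*$-solution in $B$.
\end{definition}

For a flat tensor one may differentiate the system along the interface. It follows that solutions are smooth up to the interface from both sides, with the usual interior bounds; see \cite[Lemma 3.3]{Zh20} or \cite{LN03}. In particular, flat tensors have the Lipschitz property. Moreover, if $v$ is a $G$-solution in $B_r$, its two one-sided Taylor polynomials of degree one at $0$ satisfy the transmission conditions. They therefore form some $\ell\in\mathscr L(G)$, and
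\begin{equation}\label{taylor}
|v(x)-\ell(x)|\le C\frac{|x|^2}{r^2}\fint_{B_r}|v|\qquad\text{for }x\in B_{r/4}.
\end{equation}

\begin{lemma}\label{lem.step}
There are $\theta\in(0,1/32)$ and $C$, depending only on $d,m,\Lambda$, with the following property. If $G$ is flat, $u\in L^1(B_r)$, and $v$ is a $G$-solution in $B_{r/8}$, then
\[
H_G(u;\theta r)\le\frac12H_G(u;r)+\frac Cr\fint_{B_{r/8}}|u-v| .
\]
\end{lemma}

\begin{proof}
Let $\ell$ attain $H_G(u;r)$. Applying \eqref{taylor} to $v-\ell$ in $B_{r/8}$ gives
\[
H_G(v;\theta r)\le\frac{C\theta}r\fint_{B_{r/8}}|v-\ell|\le C\theta H_G(u;r)+\frac{C\theta}r\fint_{B_{r/8}}|u-v| .
\]
Fix $\theta$ with $C\theta\le1/2$ and use the triangle inequality in $B_{\theta r}$.
\end{proof}

\subsection{Interface stability}
The error in the next lemma is linear in the $L^1$ distance between the coefficients, although one of the two tensors is merely measurable.

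\begin{lemma}\label{lem.stability}
Let $A$ and $G$ be elliptic in $B_1$, let $G$ have the Lipschitz property, and put $\tau=\fint_{B_1}|A-G|$. For every $A$-solution $u$ in $B_1$ there is a $G$-solution $v$ in $B_{1/4}$ with
\[
\fint_{B_{1/4}}|u-v|\le C\tau\,\Phi(u;1),
\]
where $C$ depends only on $d,m,\Lambda$ and $C_0$.
\end{lemma}

\begin{proof}
Assume $\Phi(u;1)=1$, so that $\norm{\nabla u}_{L^2(B_{3/4})}\le C$ by \eqref{caccioppoli}. Put
\[
a=|A-G|,\qquad F=(A-G)\nabla u,\qquad f(s)=\bigg(\int_{B_s}a|\nabla u|^2\bigg)^{1/2}.
\]
Then $\nabla\cdot(G\nabla u)=-\nabla\cdot F$.

Step 1: We show that $f(1/4)\le C\tau^{1/2}$. Let $1/4\le s<t\le3/4$. In this step the constants may depend on $t-s$. Write $u=v+w$, where $v$ is a $G$-solution in $B_t$ and $w\in H^1_0(B_t)$. The energy estimate and the Lipschitz property give $|\nabla v|\le C$ in $B_{(s+t)/2}$. Since $\nabla\cdot(A\nabla w)=-\nabla\cdot((A-G)\nabla v)$, Caccioppoli's inequality yields
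\begin{equation}\label{est.fs}
f(s)\le C\tau^{1/2}+C\norm{\nabla w}_{L^2(B_s)}\le C\tau^{1/2}+C\norm{w}_{L^2(B_t)}.
\end{equation}
Let $z\in H^1_0(B_t)$ solve $-\nabla\cdot(G^*\nabla z)=w$, and put $\gamma=\frac12-\frac1p>0$. By H\"older's inequality, the boundedness of $a$, and \eqref{meyers},
\[
\int_{B_t}|w|^2=-\int_{B_t}F\cdot\nabla z\le f(t)\bigg(\int_{B_t}a|\nabla z|^2\bigg)^{1/2}\le C\tau^\gamma f(t)\norm{w}_{L^2(B_t)}.
\]
With \eqref{est.fs} this gives
\[
f(s)\le C\tau^{1/2}+C\tau^\gamma f(t).
\]
Apply this inequality $\lceil1/(2\gamma)\rceil$ times, with equally spaced radii from $1/4$ to $3/4$. Since $f(3/4)\le C$ and $\tau\le C$, the claim follows. Consequently,
\begin{equation}\label{est.F}
\norm{F}_{L^1(B_{1/4})}\le C\tau^{1/2}f(1/4)\le C\tau .
\end{equation}

Step 2: Let $|g|\le1$ and let $z\in H^1_0(B_1)$ solve $-\nabla\cdot(G^*\nabla z)=g$. We show that $|\nabla z|\le C$ in $B_{1/4}$. Fix $x\in B_{1/4}$. Write $g=\sum_{j\ge0}g_j$, where $g_0$ is the part of $g$ outside $B_{1/2}(x)$ and, for $j\ge1$, $g_j$ is the part in $B_{2^{-j}}(x)\setminus B_{2^{-j-1}}(x)$. Split $z=\sum z_j$ accordingly. By the energy estimate and Sobolev's inequality,
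\[
\norm{\nabla z_j}_{L^2(B_1)}\le C\norm{g_j}_{L^{2d/(d+1)}}\le C2^{-j(d+1)/2}.
\]
Hence $(\fint_{B_\rho(x)}|\nabla z_j|^2)^{1/2}\le C2^{-j/2}$ for $2^{-j-2}\le\rho\le1/4$. The same bound holds for smaller $\rho$, because $z_j$ is a $G^*$-solution in $B_{2^{-j-1}}(x)$. Now sum over $j$ and let $\rho\to0$.

Step 3: Let $w\in H^1_0(B_1)$ solve $\nabla\cdot(G\nabla w)=-\nabla\cdot(F\one_{B_{1/4}})$. Then $v=u-w$ is a $G$-solution in $B_{1/4}$. For $g$ and $z$ as in Step 2, \eqref{est.F} gives
\[
\int_{B_1}w\cdot g=-\int_{B_{1/4}}F\cdot\nabla z\le C\tau .
\]
Therefore $\norm{w}_{L^1(B_1)}\le C\tau$.
\end{proof}

We can now change the comparison tensor, including the direction of its interface.

\begin{lemma}\label{lem.change}
If $G$ and $G'$ are flat and $\tau=\fint_{B_1}|G-G'|$, then for every $u\in L^1(B_r)$,
\[
H_{G'}(u;r)\le H_G(u;r)+C\tau\,\Phi(u;r).
\]
\end{lemma}

\begin{proof}
Let $\ell\in\mathscr L(G)$ attain $H_G(u;r)$. Then $\Phi(\ell;r)\le2\Phi(u;r)$. Since $\ell-\ell(0)$ is homogeneous of degree one, $H_{G'}(\ell;s)$ and $\Phi(\ell;s)$ do not depend on $s$. Lemmas \ref{lem.step} and \ref{lem.stability} therefore give
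\[
H_{G'}(\ell;r)=H_{G'}(\ell;\theta)\le\tfrac12H_{G'}(\ell;r)+C\tau\,\Phi(\ell;r).
\]
So $H_{G'}(\ell;r)\le C\tau\Phi(u;r)$, and the triangle inequality finishes the proof.
\end{proof}

\subsection{Iteration}

\begin{lemma}\label{lem.iteration}
Let $u\in L^1(B_R)$ and $r_n=\theta^nR$. Suppose that for every $n\ge0$ there are a flat tensor $G_n$, a $G_n$-solution $v_n$ in $B_{r_n/8}$ and a number $\tau_n$ such that
\begin{equation}\label{hyp.iteration}
\frac1{r_n}\fint_{B_{r_n/8}}|u-v_n|\le\tau_n\Phi(u;r_n)\qquad\text{and}\qquad\fint_{B_1}|G_n-G_{n+1}|\le\tau_n .
\end{equation}
Then $\Phi(u;r_n)\le C\exp\big(C\sum_{j<n}\tau_j\big)\Phi(u;R)$ for all $n$.
\end{lemma}

\begin{proof}
Write $\Phi_n=\Phi(u;r_n)$ and $H_n=H_{G_n}(u;r_n)$. Since $\Phi_{n+1}\le C\Phi_n$, Lemmas \ref{lem.step} and \ref{lem.change} give
\[
H_{n+1}\le\tfrac12H_n+C\tau_n\Phi_n .
\]
Let $\ell_n$ attain $H_n$ and put $p_n=\Phi(\ell_n;s)$, which does not depend on $s$. Then $|p_n-\Phi_n|\le H_n$. Comparing $\ell_n$ and $\ell_{n+1}$ with $u$ in $B_{r_{n+1}}$, we find
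\[
p_{n+1}\le p_n+\theta^{-d-1}H_n+H_{n+1}\le p_n+C_1H_n+C\tau_n\Phi_n,\qquad C_1=\theta^{-d-1}+\tfrac12 .
\]
Hence $S_n=p_n+2C_1H_n$ satisfies $\Phi_n\le S_n$, $S_0\le C\Phi_0$ and $S_{n+1}\le(1+C\tau_n)S_n$.
\end{proof}

\section{Homogenization}

In this section $h=0$, and constants depend only on the structure. Our hypotheses are invariant under translations, so we work at the origin.

\subsection{Convergence rate}
Let $\widehat A_i$ be the homogenized tensor of $A_i(0,\cdot)$. It is constant and satisfies \eqref{ellipticity} with a larger constant depending only on $d,m,\Lambda$. At scale $r\le1$ we replace the $i$th material by
\[
\overline A_i(r)=\begin{cases}\widehat A_i&\text{if }\e_i<r,\\ A_i(0,0)&\text{if }\e_i\ge r.\end{cases}
\]

We need the following special case of \cite[Theorem 4.1]{Zh20}. Divide $B_1$ by a hyperplane through $0$, and let the coefficients in the two halves be $a_\pm(x/\e_\pm)$, where $a_\pm$ are periodic and elliptic and $\e_\pm<1$. Let $u^\e$ be a solution. Let $u^0$ be the solution with coefficients $\widehat a_\pm$ and the same boundary values. Then
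\begin{equation}\label{rate}
\norm{u^\e-u^0}_{L^2(B_1)}\le C(\e_+^\sigma+\e_-^\sigma)\norm{\nabla u^\e}_{L^2(B_1)},
\end{equation}
where $C$ and $\sigma>0$ depend only on $d,m,\Lambda$ and the cells. We may assume $\sigma\le\alpha$. Define
\[
\omega(r)=r^\sigma+\sum_{i=0}^M\min\{\e_i/r,\ r/\e_i\}^\sigma .
\]
Summing geometric series gives $\sum_{n\ge0}\omega(\theta^nR)\le C$ for all $R\le1$, whatever the $\e_i$ are.

\begin{lemma}\label{lem.rate}
Assume that the partition is flat at $0$ and $r\le1$. Let $G$ be the flat tensor equal to $\overline A_i(r)$ in $\Omega_i$. For every $A^\e$-solution $u$ in $B_{r/4}$ there is a $G$-solution $v$ in $B_{r/8}$ with
\[
\frac1r\fint_{B_{r/8}}|u-v|\le C\omega(r)\Phi(u;r/4).
\]
\end{lemma}

\begin{proof}
In $\Omega_i$ let $A'(x)=A_i(0,x/\e_i)$ if $\e_i<r$, and $A'(x)=A_i(0,0)$ otherwise. By \eqref{holder}, $|A^\e-A'|\le C\omega(r)$ in $B_r$. Let $u'$ and $v$ be the $A'$-solution and the $G$-solution in $B_{r/8}$ with the boundary values of $u$. Estimate $u-u'$ by the energy inequality. Estimate $u'-v$ by \eqref{rate} after rescaling, regarding a constant tensor as periodic at an arbitrarily small scale. This gives
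\[
\frac1r\fint_{B_{r/8}}|u-v|\le C\omega(r)\bigg(\fint_{B_{r/8}}|\nabla u|^2\bigg)^{1/2},
\]
and \eqref{caccioppoli} completes the proof.
\end{proof}

\subsection{The pointwise estimate}

\begin{proof}[Proof of Theorem \ref{thm.point}]
By Remark \ref{rmk.h} we may take $h=0$. We may also assume $x=0$ and $r\le R/2$. Let $r_n=\theta^nR$ and choose $n$ with $r_{n+1}<2r\le r_n$. By \eqref{caccioppoli} and Poincar\'e's inequality, it suffices to prove
\begin{equation}\label{goal}
\Phi(u;r_n)\le C\exp\bigg(C\int_{r_n}^R\beta(0,t)\frac{dt}t\bigg)\Phi(u;R).
\end{equation}

Step 1: The partition is flat at $0$. Let $G_j$ equal $\overline A_i(r_j)$ in $\Omega_i$. We have $G_j=G_{j+1}$ unless some $\e_i$ lies in $[r_{j+1},r_j)$, and in that case $\omega(r_j)\ge\theta^\sigma$. Together with Lemma \ref{lem.rate}, this shows that \eqref{hyp.iteration} holds with $\tau_j=C\omega(r_j)$. Lemma \ref{lem.iteration} gives \eqref{goal}, with $\beta=0$.

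Step 2: If the partition is flat at $0$, then $A^\e$ has the Lipschitz property. Let $u$ be a solution in a ball $B\subset B_1$ of radius $\rho$, and let $y\in\frac12B$ be a Lebesgue point of $|\nabla u|^2$ at distance $t>0$ from the hyperplane. If $t\ge\rho/10$, apply Step 1 in $B_{\rho/10}(y)$, which lies in one phase. Otherwise let $y^*$ be the projection of $y$ on the hyperplane. Step 1, applied at $y$ and then at $y^*$, gives
\[
|\nabla u(y)|^2\le C\fint_{B_t(y)}|\nabla u|^2\le C\fint_{B_{2t}(y^*)}|\nabla u|^2\le C\fint_{B_{\rho/4}(y^*)}|\nabla u|^2\le C\fint_B|\nabla u|^2 .
\]
The adjoint materials satisfy the same hypotheses, so the claim follows.

Step 3: The general case. Put $\beta_j=\beta(0,r_j)$ and choose a partition $\mathcal P_j$, flat at $0$, that attains it. Let $A^{(j)}$ be the tensor in \eqref{eq.main} built from $\mathcal P_j$. Let $G_j$ be the flat tensor built from $\mathcal P_j$ and the $\overline A_i(r_j)$. Then $\fint_{B_{r_j}}|A^\e-A^{(j)}|\le C\beta_j$. By Step 2 and Lemma \ref{lem.stability}, rescaled, there is an $A^{(j)}$-solution $u_j$ in $B_{r_j/4}$ with
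\[
\frac1{r_j}\fint_{B_{r_j/4}}|u-u_j|\le C\beta_j\Phi(u;r_j).
\]
In particular $\Phi(u_j;r_j/4)\le C\Phi(u;r_j)$. Applying Lemma \ref{lem.rate} to $u_j$, we obtain the first inequality in \eqref{hyp.iteration} with
\[
\tau_j=C\big(\beta_j+\omega(r_j)\big).
\]

For the second inequality, note that $\beta(0,s)\le(t/s)^d\beta(0,t)$ for $s\le t$. Hence $\mathcal P_j$ and $\mathcal P_{j+1}$ differ on a fraction at most $C\beta_j$ of $B_{r_{j+1}}$. They are dilation invariant, so the same is true in $B_1$. The change in the $\overline A_i$ is handled as in Step 1.

Finally, $\beta_0\le1$ and $\beta_j\le C\int_{r_j}^{r_{j-1}}\beta(0,t)\,dt/t$ for $j\ge1$. So Lemma \ref{lem.iteration} gives \eqref{goal}.
\end{proof}

\section{Uniform Lipschitz estimate}

\subsection{Affine limits}
We say that sets converge if their indicator functions converge in $L^1_{\mathrm{loc}}$. For an affine-invariant family $\K$, let $\Kb$ be the family of all limits of positive measure of members of $\K$. It is affine invariant and closed under such limits.

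We use the following standard facts. A sequence of open convex sets $U_n$ containing a fixed ball has a subsequence that converges to an open convex set $U$. Each compact subset of $U$ then eventually lies in $U_n$, and each point outside $\overline U$ eventually lies outside $U_n$. If $U\in\Kb$ is open and convex and a $2$-plane $P$ meets $U$, then stretching the directions normal to $P$ shows that
\begin{equation}\label{section}
(U\cap P)\times\R^{d-2}\in\Kb .
\end{equation}
A \emph{corner} of $U$ is a boundary point with more than one supporting hyperplane. Let $W=\{x\in\R^d:x_1>|x_2|\}$.

\begin{proposition}[cf.\ \cite{Be03}]\label{prop.hyperbolic}
For an affine-invariant family $\K$ of convex bodies, the following are equivalent:
\begin{itemize}
\item[(i)] the members of $\K$ are $\delta$-hyperbolic with a common $\delta$;
\item[(ii)] $W\notin\Kb$;
\item[(iii)] no member of $\Kb$ has a corner.
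\end{itemize}
\end{proposition}

\begin{proof}
(i) $\Rightarrow$ (ii): Otherwise some $D_n\in\K$ converge to $Q\times\R^{d-2}$, where $Q=(0,\infty)^2$. The endpoints of chords converge, possibly to infinity. So \eqref{gromov} passes to the limit metric
\[
d_Q(x,y)=\tfrac12\operatorname{diam}\big\{0,\ \log(x_1/y_1),\ \log(x_2/y_2)\big\}.
\]
For $x=(e^t,e^t)$, $y=(e^{-t},e^{-t})$, $z=(e^t,e^{-t})$ and $w=(e^{-t},e^t)$ it reads $3t\le2t+\delta$, which is false for large $t$.

(ii) $\Rightarrow$ (iii): Suppose that a member of $\Kb$ has a corner at $0$. Its open tangent cone $U$ belongs to $\Kb$, and two independent linear functionals are positive on $U$. Choose a $2$-plane $P$ through $0$ that meets $U$ and on which they remain independent. Then $U\cap P$ is a sector of angle less than $\pi$, and \eqref{section} gives $W\in\Kb$.

(iii) $\Rightarrow$ (i): Let $U\subset\R^2$ be an open convex set that contains no line, with $U\times\R^{d-2}\in\Kb$. We claim that $\partial U$ contains no segment and that $U$ has at most one direction of recession. If $\partial U$ contains a segment, we may assume that $U\subset\{x_2>0\}$ and that $I\times\{0\}$ is a maximal open segment in $\partial U$. Here $I\neq\R$. Stretching $x_2$ produces the limit $I\times(0,\infty)$, which has a corner. If $U$ has two directions of recession, then $t^{-1}U$ converges as $t\to\infty$ to a sector of angle less than $\pi$. This proves the claim.

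By \eqref{section}, the members of $\K$ are strictly convex, so segments are their only geodesics. It therefore suffices to show that straight triangles are uniformly thin \cite[III.H.1.22]{BH99}. Suppose they are not. Then there are plane sections $U_n$ of members of $\K$, points $x_n,y_n,z_n\in U_n$, and points $p_n\in[x_n,y_n]$ whose Hilbert distance to $[x_n,z_n]\cup[y_n,z_n]$ tends to infinity. By John's theorem we may assume that $p_n=0$ and $B_1\subset U_n\cap(-U_n)\subset B_2$. A subsequence converges to a set $U$ that contains no line, and the claim applies to $U$.

The polar sets $U_n^\circ$ converge to $U^\circ$, which has nonempty interior. So there are $\xi\in\R^2$ and $c>0$ with $1-\xi\cdot x\ge c|x|$ on $U_n$ for large $n$. The projective map $x\mapsto x/(1-\xi\cdot x)$ preserves segments and Hilbert distances. After applying it, the $U_n$ are uniformly bounded, and by the claim their limit $U$ is strictly convex. Along a subsequence, $x_n,y_n,z_n$ converge to $x,y\in\partial U$ and $z\in\overline U$. Since $0\in[x,y]$, we have $x\ne y$, and we may assume $z\ne x$. The midpoint of $[x,z]$ lies in $U$. Hence the midpoint of $[x_n,z_n]$ stays at bounded Hilbert distance from $p_n$, a contradiction.
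\end{proof}

\subsection{Decay estimates}
Let $D$ be a convex body with $0\in\partial D$, and let $\Theta$ be as in \eqref{beta.convex}. The function $\Theta$ is continuous and nonincreasing, is at most $1/2$, and tends to $0$ at infinity. By John's theorem, a convex subset of $B_1$ of volume $\mu|B_1|$ contains a ball of radius $c\mu$ and lies in a slab of width $C\mu^{1/d}$.

\begin{lemma}\label{lem.graph}
Suppose $\Theta(1)\ge\mu>0$. There is $b=b(d,\mu)\in(0,1)$ such that, after a rotation,
\[
D\cap B_b=\{x_d>\psi(x')\}\cap B_b,
\]
where $\psi$ is convex on $\{|x'|<b\}$ and $|\psi(x')|\le|x'|/b$. Let $l\le\psi$ be a linear function and put $f=\psi-l$. Then, for $0<t\le b$,
\begin{equation}\label{est.sliver}
\int_{|x'|<bt/2}f\le\Big(\frac12-\Theta(t)\Big)|B_t|\le\int_{|x'|<t}f .
\end{equation}
\end{lemma}

\begin{proof}
After a rotation, $D\cap B_1$ contains a ball $B_b(se_d)$ with $b\le s<1$. Let $\psi$ describe the lower boundary of $D$ over $\{|x'|<b\}$. It is convex, $\psi(0)=0$ and $\psi\le1$. Hence $|\psi|$ and $|l|$ are at most $|x'|/b$. The middle term in \eqref{est.sliver} is the volume of $\{l(x')<x_d\le\psi(x')\}\cap B_t$, and both inequalities follow.
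\end{proof}

\begin{proposition}\label{prop.decay}
There are $C,\gamma>0$, depending only on $d$ and $\delta$, with the following property. If $D$ is $\delta$-hyperbolic and $x\in\partial D$, then for some $r_0>0$,
\[
\beta_D(x,r)\le C\min\{r/r_0,\ r_0/r\}^\gamma\qquad\text{for all }r>0 .
\]
\end{proposition}

\begin{proof}
Let $\K$ be the family of all $\delta$-hyperbolic convex bodies. By Proposition \ref{prop.hyperbolic}, no member of $\Kb$ has a corner. Take $x=0$. We show that for some $T=T(d,\delta)>1$,
\begin{align}
\Theta(r)\le\tfrac18\quad&\Longrightarrow\quad\Theta(r/T)\ge2\Theta(r),\label{thin}\\
\Theta(r)\ge\tfrac18\quad&\Longrightarrow\quad\tfrac12-\Theta(r/T)\le\tfrac12\big(\tfrac12-\Theta(r)\big).\label{thick}
\end{align}
Since $D$ has no corner, $\Theta(0+)=1/2$, and we can choose $r_0$ with $\Theta(r_0)=1/8$. Iterating \eqref{thin} above $r_0$ and \eqref{thick} below $r_0$ then proves the proposition. By scaling, it suffices to prove both implications for $r=1$.

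Step 1: Proof of \eqref{thin}. Suppose that $D_n\in\K$ satisfy $\Theta_n(1)\le1/8$ and $\Theta_n(1/n)<2\Theta_n(1)$. By John's theorem there are linear maps $T_n$ such that $Z_n=T_n(D_n\cap B_1)$ satisfies $B_1(z_n)\subset Z_n\subset B_d(z_n)$. Here $|z_n|\le d$, because $0\in\overline{Z_n}$. The centred ellipsoid $E_n=T_nB_1$ contains $B_1(\pm z_n)$, and hence $B_1$. Along a subsequence,
\[
T_nD_n\to U\in\Kb,\qquad E_n\to E,\qquad|Z_n|\to V\in(0,\infty),
\]
where $0\in\partial U$ and $E=-E$ is open and convex. If $E$ is bounded, then $|E|=\lim|E_n|\ge8V$. Otherwise $|E|=\infty$. On the other hand, for $1\le t\le n$,
\[
|tT_nD_n\cap E_n|=\Theta_n(1/t)|E_n|\le2\Theta_n(1)|E_n|=2|Z_n| .
\]
So $|tU\cap E|\le2V$ for all $t\ge1$. Since $U$ has no corner, $tU$ increases to a half-space as $t\to\infty$. It follows that $|E|\le4V$, a contradiction.

Step 2: Proof of \eqref{thick}. Suppose that $D_n\in\K$ satisfy $\Theta_n(1)\ge1/8$ and $\frac12-\Theta_n(1/n)>s_n/2$, where $s_n=\frac12-\Theta_n(1)$. Then $s_n>0$. Apply Lemma \ref{lem.graph} with $\mu=1/8$ and put $g_n=(\psi_n-l_n)/s_n$. By \eqref{est.sliver} and the monotonicity of $\Theta_n$,
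\begin{equation}\label{est.gn}
\int_{|x'|<b^2/2}g_n\le|B_b|\qquad\text{and}\qquad\int_{|x'|<t}g_n\ge\frac12|B_t|\quad\text{for }\frac1n\le t\le b .
\end{equation}
The $g_n$ are convex and nonnegative. By the first inequality, a subsequence converges uniformly near $0$ to a convex function $g\ge0$ with $g(0)=0$. Consider the images of $D_n$ under the maps $(x',x_d)\mapsto(x',(x_d-l_n(x'))/s_n)$. A subsequence converges to a member of $\Kb$ that coincides with $\{x_d>g(x')\}$ near $0$. This set has no corner, so $g(x')=o(|x'|)$. Then $\int_{|x'|<t}g=o(t^d)$, which contradicts the second inequality in \eqref{est.gn}.
\end{proof}

\subsection{Conclusion}
It remains to treat points off the interfaces and several inclusions. Note that $\beta_D(x,r)$ is the minimum of $|(D\triangle H)\cap B_r(x)|/|B_r|$, where $H$ is $\emptyset$, $\R^d$, or a half-space with $x\in\partial H$.

\begin{lemma}\label{lem.sum}
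{\rm(i)} Let $D$ be a bounded open set, let $x^*\in\partial D$ be a nearest boundary point to $x$, and let $\rho=|x-x^*|$. Then $\beta_D(x,r)=0$ for $r\le\rho$, and
\[
\beta_D(x,r)\le2^d\beta_D(x^*,2r)+C\rho/r\qquad\text{for }r>\rho .
\]
{\rm(ii)} Let $D_j$ be at most countably many disjoint sets, each lying in one phase, and let the rest of $\R^d$ lie in $\Omega_0$. Then $\beta\le3\sum_j\beta_{D_j}$.
\end{lemma}

\begin{proof}
For (i), use $B_r(x)\subset B_{2r}(x^*)$ and translate the optimal set $H$ by $x-x^*$.

For (ii), let $B=B_r(x)$, let $H_j$ attain $\beta_{D_j}(x,r)$, and put $s=\sum_j\beta_{D_j}(x,r)$. We may assume $s<1/3$. Since $\sum_j|H_j\cap B|\le(1+s)|B|$, at most two of the $H_j$ are nonempty. If at most one is, then replacing each $D_j$ by $H_j$ gives a flat partition with error at most $s$. If $H_1$ and $H_2$ are nonempty, both are half-spaces, and
\[
|B\setminus(H_1\cup H_2)|=|B\cap H_1\cap H_2|\le s|B| .
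\]
Assign $H_1$ to the phase of $D_1$ and its complement to the phase of $D_2$. The error is at most $2s$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.Lip}]
Proposition \ref{prop.decay} and Lemma \ref{lem.sum} give
\[
\int_0^\infty\beta(x,t)\frac{dt}t\le CN\qquad\text{for every }x\in\R^d .
\]
Apply Theorem \ref{thm.point} at $x\in B_{1/2}$ with $R=1/2$, and let $r\to0$.
\end{proof}

\begin{remark}
Only the inclusions that are close to $x$ in an affine sense contribute much, and there may be infinitely many inclusions. Let $t_j(x)$ be the infimum of those $t\ge1$ for which $x\in z+t(D_j-z)$ for some $z\in D_j$. If $D_j$ fills a fraction $\mu$ of $B_r(x)$, then $D_j\cap B_r(x)$ contains a ball of radius $c\mu r$. Hence $\beta_{D_j}(x,r)\le\mu\le C/t_j(x)$. Since also $\int_0^\infty\beta_{D_j}(x,r)^{1/2}dr/r\le C$, the same proof gives, for a.e.\ $x\in B_{1/2}$,
\[
|\nabla u(x)|\le C\exp\Big(C\sum_jt_j(x)^{-1/2}\Big)\big(\norm{\nabla u}_{L^2(B_1)}+\norm{h}_\alpha\big).
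\]
\end{remark}

\begin{remark}\label{rmk.earlier}
If $\partial D$ is $C^{1,\alpha}$, then $\beta_D(x,r)\le Cr^\alpha$ for $x\in\partial D$. So Theorem \ref{thm.point} and Lemma \ref{lem.sum} also give the Lipschitz estimate for touching $C^{1,\alpha}$ inclusions, with or without periodic structure. A H\"older continuous jump $g$ of the flux across a graph $x_d=\psi(x')$, as in \cite{Zh20}, is included. To produce it, add the divergence-free field $\pm\sqrt{1+|\nabla\psi(x')|^2}\,e_d\otimes g(x')$ to $h$ on one side.
\end{remark}

\section{Sharpness}

\subsection{Necessity of hyperbolicity}

\begin{proof}[Proof of Theorem \ref{thm.converse}]
Step 1: The estimate \eqref{est.scalar} holds for every $U\in\Kb$. Let $D_n\to U$ with $D_n\in\K$, and let $u$ be a solution for $U$ in $B_1$. Let $u_n$ be the solution for $D_n$ with the same boundary values. Then
\[
\norm{\nabla(u_n-u)}_{L^2(B_1)}\le C\norm{(\one_{D_n}-\one_U)\nabla u}_{L^2(B_1)}\to0,
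\]
and \eqref{est.scalar} passes to the limit.

Step 2: Neither $W$ nor $X=\{|x_1|>|x_2|\}$ belongs to $\Kb$. By Step 1 it suffices to find solutions $\rho^s\phi(\vartheta)$ with $0<s<1$, where $(\rho,\vartheta)$ are polar coordinates in the $(x_1,x_2)$-plane.

For $W$ and $k>1$, take $\phi=\cos s\vartheta$ for $|\vartheta|<\pi/4$, and a multiple of $\cos s(\pi-|\vartheta|)$ for $\pi/4<|\vartheta|\le\pi$. For $k<1$, take $\sin s\vartheta$ and a multiple of $\operatorname{sgn}(\vartheta)\sin s(\pi-|\vartheta|)$ instead. In both cases the transmission conditions reduce to
\[
\max\{k,1/k\}\tan(s\pi/4)=-\tan(3s\pi/4).
\]
The right-hand side tends to $+\infty$ as $s\downarrow2/3$ and equals $1$ at $s=1$. So there is a root in $(2/3,1)$.

For $X$ we may assume $k>1$, after exchanging the two phases. Take $\phi=\cos s\vartheta$ for $|\vartheta|<\pi/4$ and a multiple of $\sin s(\pi/2-\vartheta)$ for $\pi/4<\vartheta<3\pi/4$, and extend by $\phi(\vartheta+\pi)=-\phi(\vartheta)$. The conditions reduce to $\tan^2(s\pi/4)=1/k$, which has a root in $(0,1)$.

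Step 3: Let $d\ge3$ and let $D\in\K$ have smooth connected boundary. Suppose that the second fundamental form is indefinite at some point. In suitable affine coordinates centred there, $D$ is locally given by
\[
x_d>x_2^2-x_1^2+\sum_{2<i<d}c_ix_i^2+O(|x'|^3).
\]
Substitute $x=(ty_1,ty_2,t^3y_3,\dots,t^3y_d)$ and let $t\to0$. The resulting affine images of $D$ converge to $X$, contrary to Step 2. Thus the second fundamental form is semidefinite everywhere, and $\partial D$ has nonnegative sectional curvature. A smooth compact connected hypersurface of $\R^d$, $d\ge3$, with this property bounds a convex body \cite{Sa60}. So all members of $\K$ are convex. Since $W\notin\Kb$, Proposition \ref{prop.hyperbolic} completes the proof.
\end{proof}

\subsection{General convex inclusions}

\begin{proof}[Proof of Theorem \ref{thm.sharp}]
Part (i): The upper bound follows from Theorem \ref{thm.point}, Lemma \ref{lem.sum}(i) and scaling. For the lower bound, assume $L=L(D)<\infty$ and $0\in\partial D$.

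Let $0<r<R$ and let $e,\nu$ be unit vectors. Choose a radial cutoff $\eta\ge0$ that equals $1$ for $r\le|x|\le R$, is supported in $r/2<|x|<2R$, and satisfies $|\nabla^j\eta|\le C|x|^{-j}$ for $j\le2$. We claim that
\begin{equation}\label{est.test}
\bigg|\int_De\cdot\nabla\phi\bigg|\le CL,\qquad\text{where }\phi(x)=\eta(x)\frac{\nu\cdot x}{|x|^d}.
\end{equation}
Let $u_\kappa$ solve $\nabla\cdot((1+\kappa\one_D)\nabla u_\kappa)=0$ in $B_{4R}$ with boundary values $e\cdot x$. The map $\kappa\mapsto u_\kappa\in H^1$ is holomorphic for $|\kappa|<1$, and $|\nabla u_\kappa|\le CL$ in $B_{2R}$ for $|\kappa|=1/2$. By Cauchy's formula, $w=\partial_\kappa u_\kappa|_{\kappa=0}$ satisfies $|\nabla w|\le CL$ in $B_{2R}$. Since $\Delta w=-\nabla\cdot(\one_De)$,
\[
\int_De\cdot\nabla\phi=\int(w-w(0))\Delta\phi .
\]
The function $\Delta\phi$ is supported in two dyadic annuli and is bounded by $C|x|^{-d-1}$. This proves \eqref{est.test}.

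Let $\mu=\mu(d)$ be small, and suppose first that $\Theta(r)\le\mu$. Then $D\cap B_r$ lies in a slab $|x\cdot\nu|\le C\mu^{1/d}r$. As $D$ is convex and $0\in\overline D$, we get $d(x\cdot\nu)^2\le|x|^2/2$ for all $x\in D\setminus B_r$. At these points $\nu\cdot\nabla(\nu\cdot x/|x|^d)\ge\frac12|x|^{-d}$. Take $e=\nu$ in \eqref{est.test} and let $R\to\infty$. The two annuli contribute at most $C$, so
\begin{equation}\label{est.outer}
\int_r^\infty\Theta(t)\frac{dt}t\le C+C\int_{D\setminus B_r}\frac{dx}{|x|^d}\le CL .
\end{equation}

Suppose next that $\Theta(r_1)\ge\mu$. Rescale so that $r_1=1$ and use Lemma \ref{lem.graph}. In \eqref{est.test} take $e=e_d$ and $R=b/2$, and let $\nu$ be the upward unit normal of the graph of $l$. We have $\int_D\partial_d\phi=-\int\phi(x',\psi(x'))\,dx'$ and $\nu\cdot(x',\psi(x'))\ge cf(x')\ge0$. Letting $r\to0$ and using \eqref{est.sliver}, we obtain
\begin{equation}\label{est.inner}
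\int_0^{r_1}\Big(\frac12-\Theta(t)\Big)\frac{dt}t\le C+C\int_{|x'|<b^2/4}\frac{f(x')}{|x'|^d}\,dx'\le CL .
\end{equation}
Since $\Theta$ is monotone, \eqref{est.outer}, \eqref{est.inner} and \eqref{beta.convex} give $J(D)\le CL$.

Part (ii): Here the constants may depend on $D$ and $k$. Let $\Gamma$ be the fundamental solution of $-\Delta$ and $\mathbf n$ the outer normal of $D$. For $x\in\partial D$ and $y\in\overline D$ put
\[
P(x,y)=\frac{(x-y)\cdot\mathbf n(x)}{|\mathbb S^{d-1}|\,|x-y|^d}\ge0,\qquad K^*\varphi(x)=\int_{\partial D}P(x,y)\varphi(y)\,dS(y).
\]
Fix $z\in D$, so that $c\le P(\cdot,z)\le C$, and let $\lambda=\frac{k+1}{2(k-1)}>\frac12$. On a bounded Lipschitz domain, $\lambda-K^*$ is invertible on $L^2(\partial D)$ for real $\lambda>1/2$; see \cite{EFV92} and \cite[Chapter 2]{AK07}. Let $\varphi\in L^2(\partial D)$ solve
\begin{equation}\label{eq.density}
\lambda\varphi=P(\cdot,z)+K^*\varphi .
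\end{equation}
By Gauss' formula, $\int_{\partial D}P(x,y)\,dS(x)=1/2$ for a.e.\ $y\in\partial D$. So the Neumann series for $\varphi$ converges in $L^1$, and $\varphi\ge0$. The jump relations and \eqref{eq.density} show that
\[
u=\Gamma(\cdot-z)+\int_{\partial D}\Gamma(\cdot-y)\varphi(y)\,dS(y)
\]
solves the conductivity equation away from $z$. There we also have $-\Delta u=\varphi\,dS$.

Let the given boundary point be $0$, and use the coordinates of Lemma \ref{lem.graph}. Put $\rho=b^2/4$, regard $\varphi$ as a function of $x'$ for $|x'|<\rho$, and define
\[
I(r)=\int_{r<|y'|<\rho}\frac{f(y')}{|y'|^d}\,dy' .
\]
Let $l_{x'}\le\psi$ be the affine function tangent to $\psi$ at $x'$. In \eqref{eq.density} we keep only the points with $|x'|<|y'|<\rho$, for which $|x-y|\le C|y'|$. This gives
\[
\varphi(x')\ge c_1+c_1\int_{|x'|<|y'|<\rho}\frac{\psi(y')-l_{x'}(y')}{|y'|^d}\,\varphi(y')\,dy'\qquad\text{for a.e. }x' .
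\]
Linear functions have mean zero on spheres centred at $0$, and $l_{x'}(0)\le0$. Hence $\int(\psi-l_{x'})g\ge\int fg$ for every radial $g\ge0$. By induction, $\varphi(x')\ge c_1\sum_{j\le n}(c_1I(|x'|))^j/j!$ for all $n$, and so
\[
\varphi(x')\ge c_1e^{c_1I(|x'|)}.
\]
Testing $-\Delta u=\varphi\,dS$ with a cutoff function in $B_r$ gives, for small $r$,
\[
\bigg(\fint_{B_r}|\nabla u|^2\bigg)^{1/2}\ge cr^{1-d}\int_{\partial D\cap B_{r/2}}\varphi\,dS\ge ce^{c_1I(r)}.
\]
Finally, \eqref{est.sliver} and $f(y')\le C|y'|$ imply $\int_r^1\beta_D(0,t)\,dt/t\le CI(r)+C$. This completes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AK07} H. Ammari and H. Kang, \emph{Polarization and moment tensors}, Springer, New York, 2007.

\bibitem{AS16} S. N. Armstrong and C. K. Smart, \emph{Quantitative stochastic homogenization of convex integral functionals}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{49} (2016), 423--481.

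\bibitem{AL87} M. Avellaneda and F.-H. Lin, \emph{Compactness methods in the theory of homogenization}, Comm. Pure Appl. Math. \textbf{40} (1987), 803--847.

\bibitem{Be03} Y. Benoist, \emph{Convexes hyperboliques et fonctions quasisym\'etriques}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{97} (2003), 181--237.

\bibitem{Bz60} J.-P. Benz\'ecri, \emph{Sur les vari\'et\'es localement affines et localement projectives}, Bull. Soc. Math. France \textbf{88} (1960), 229--332.

\bibitem{BV00} E. Bonnetier and M. Vogelius, \emph{An elliptic regularity result for a composite medium with ``touching'' fibers of circular cross-section}, SIAM J. Math. Anal. \textbf{31} (2000), 651--677.

\bibitem{BH99} M. R. Bridson and A. Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, Berlin, 1999.

\bibitem{CV03} Y. Capdeboscq and M. S. Vogelius, \emph{A general representation formula for boundary voltage perturbations caused by internal conductivity inhomogeneities of low volume fraction}, M2AN Math. Model. Numer. Anal. \textbf{37} (2003), 159--173.

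\bibitem{Do12} H. Dong, \emph{Gradient estimates for parabolic and elliptic systems from linear laminates}, Arch. Ration. Mech. Anal. \textbf{205} (2012), 119--149.

\bibitem{DK17} H. Dong and S. Kim, \emph{On $C^1$, $C^2$, and weak type-$(1,1)$ estimates for linear elliptic operators}, Comm. Partial Differential Equations \textbf{42} (2017), 417--435.

\bibitem{DX19} H. Dong and L. Xu, \emph{Gradient estimates for divergence form elliptic systems arising from composite material}, SIAM J. Math. Anal. \textbf{51} (2019), 2444--2478.

\bibitem{EFV92} L. Escauriaza, E. B. Fabes and G. Verchota, \emph{On a regularity theorem for weak solutions to transmission problems with internal Lipschitz boundaries}, Proc. Amer. Math. Soc. \textbf{115} (1992), 1069--1076.

\bibitem{Es57} J. D. Eshelby, \emph{The determination of the elastic field of an ellipsoidal inclusion, and related problems}, Proc. Roy. Soc. London Ser. A \textbf{241} (1957), 376--396.

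\bibitem{FSS92} E. Fabes, M. Sand and J. K. Seo, \emph{The spectral radius of the classical layer potentials on convex domains}, IMA Vol. Math. Appl. \textbf{42}, Springer, 1992, 129--137.

\bibitem{Jo19} M. Josien, \emph{Some quantitative homogenization results in a simple case of interface}, Comm. Partial Differential Equations \textbf{44} (2019), 907--939.

\bibitem{JR21} M. Josien and C. Raithel, \emph{Quantitative homogenization for the case of an interface between two heterogeneous media}, SIAM J. Math. Anal. \textbf{53} (2021), 813--854.

\bibitem{KN02} A. Karlsson and G. A. Noskov, \emph{The Hilbert metric and Gromov hyperbolicity}, Enseign. Math. \textbf{48} (2002), 73--89.

\bibitem{Ke74} R. B. Kellogg, \emph{On the Poisson equation with intersecting interfaces}, Applicable Anal. \textbf{4} (1974), 101--129.

\bibitem{KS22} Y. Kim and P. Shin, \emph{Gradient type estimates for linear elliptic systems from composite materials}, arXiv:2206.07880.

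\bibitem{LN03} Y. Y. Li and L. Nirenberg, \emph{Estimates for elliptic systems from composite material}, Comm. Pure Appl. Math. \textbf{56} (2003), 892--925.

\bibitem{LV00} Y. Y. Li and M. Vogelius, \emph{Gradient estimates for solutions to divergence form elliptic equations with discontinuous coefficients}, Arch. Ration. Mech. Anal. \textbf{153} (2000), 91--151.

\bibitem{MM21} V. Maz'ya and R. McOwen, \emph{Gradient estimate for solutions of second-order elliptic equations}, arXiv:2111.11479.

\bibitem{Ng22} L. Nguyen, \emph{Mean oscillation gradient estimates for elliptic systems in divergence form with VMO coefficients}, arXiv:2204.12958.

\bibitem{Sa60} R. Sacksteder, \emph{On hypersurfaces with no negative sectional curvatures}, Amer. J. Math. \textbf{82} (1960), 609--630.

\bibitem{Sh17} Z. Shen, \emph{Boundary estimates in elliptic homogenization}, Anal. PDE \textbf{10} (2017), 653--694.

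\bibitem{Zh20} J. Zhuge, \emph{Regularity of a transmission problem and periodic homogenization}, arXiv:2008.06797.

\bibitem{Zi22} A. Zimmer, \emph{Subelliptic estimates from Gromov hyperbolicity}, Adv. Math. \textbf{402} (2022).

\end{thebibliography}

\end{document}
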